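\documentclass[aps,pra,amsmath,amssymb,preprint,11pt]{revtex4}
\newcommand{\beq}{\begin{equation}}
\newcommand{\eeq}{\end{equation}}
\newcommand{\kt}{\rangle}
\newcommand{\br}{\langle}
\newcommand{\eps}{\epsilon}
\newcommand{\one}{\mathbf{1}}
\begin{document}

\title{Shuffling cards; diffraction at a corner; and the eigenstates of the quantum baker's map}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Eigenstates of the quantum baker's map have been seen numerically to be compressed in the eigenbasis of the perfect shuffle, which is also Shor's modular multiplication by two. The law behind this compression is derived, with no arithmetic condition on the even dimension $N$. Almost every individual eigenstate has the same explicit line shape in that basis. Its participation ratio is then asymptotically at most $N/4.6$ for the usual map, and $N/6$ for the map built from the shuffle. We next show that shuffling leaves the coarse position distribution of \emph{every} eigenstate of the usual map unchanged up to the Ehrenfest time. This rests on a proof that no eigenstate is appreciably diffracted at the discontinuities. It follows that every semiclassical measure of this map is invariant, has at least half the maximal entropy, and has full support.
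\end{abstract}
\maketitle

Stretching the unit square to twice its width, cutting it in two and stacking the pieces gives the baker's map, $T(q,p)=(2q-a,(p+a)/2)$ with $a=\lfloor 2q\rfloor$. If $q=0.a_0a_1\ldots$ and $p=0.a_{-1}a_{-2}\ldots$ in binary, $T$ shifts the string of digits. The area measure makes these digits independent and fair, and is the only invariant measure with the maximal entropy $\log 2$. There are many others, carried for instance by periodic orbits or Cantor sets. On the torus $T$ is discontinuous, and its fixed point at the corner lies on the discontinuity.

We use the quantization of Balazs and Voros \cite{BV} in Saraceno's symmetric form \cite{Sar}. Let $N=2M$, $K=\log_2N$ and $e(z)=e^{2\pi iz}$. Positions and momenta are labelled by half-integers $x,k\in\{\frac12,\ldots,N-\frac12\}$, with $\hat q=x/N$ and $\hat p=k/N$, and states are extended by $\psi(x+N)=-\psi(x)$. The momentum representation is $\hat\psi=G_N\psi$, where $G_N(k,x)=N^{-1/2}e(-kx/N)$. The quantum baker's map is $B=G_N^{-1}(G_M\oplus G_M)$, that is,
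\beq
\widehat{B\psi}(aM+l)=\frac1{\sqrt M}\sum_{0<x<M}e(-lx/M)\,\psi(aM+x),\qquad a=0,1,\quad 0<l<M.
\label{B}
\eeq
If $P_a$ and $\Pi_a$ project on the halves of position and momentum space, then $BP_a=\Pi_aB$. The parity $R:x\mapsto N-x$ commutes with $B$. Also $\overline B=G_NB^{-1}G_N^{-1}$, so if $\psi$ is an eigenstate then so is $\overline{G_N\psi}$, with position and momentum exchanged. We refer to this as time reversal.

The shuffle $S$ is the permutation sending $aM+x$ to $2x+a-\frac12$, for $0<x<M$. On the labels $n=x-\frac12$ it is multiplication by $2$ modulo $N-1$, as in Shor's algorithm \cite{Shor}. Lakshminarayan \cite{L05} built from it a second baker's map, $B_S=\sqrt2\sum_a\Pi_aSP_a$. He found numerically that eigenstates of both maps are compressed about fivefold or more in the eigenbasis of $S$. Related solvable bases were developed for $N$ a power of two \cite{LM,ES}, and modular multiplication was later written as an exact superposition of baker's maps \cite{L07,PVSG}. In these works the compression of eigenstates remains a numerical finding.

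The main rigorous results on the eigenstates are quantum ergodicity \cite{DNW} and its refinement to spectral windows \cite{Shou}, both of which allow exceptional states. Entropy bounds for all states are known for the Walsh quantization \cite{AN}, which has no diffraction, and for quantized interval maps \cite{Gut}. Full support of the limiting measures is known for smooth systems such as hyperbolic surfaces \cite{DJ} and cat maps \cite{Sch}. To our knowledge neither property has been proved for $B$. The Egorov theorem of \cite{DNW} applies only away from the discontinuities, where an exceptional state might concentrate.

We prove three statements. The first concerns the compression itself. Let $W$ be $B$ or $B_S$, and let $W\psi=e^{i\theta}\psi$ with $\psi$ normalized and of definite parity. Let $\phi_r$ be any orthonormal eigenbasis of $S$ and $R$, with $S\phi_r=e^{i\omega_r}\phi_r$. The strength function of $\psi$ is the measure giving weight $|\br\phi_r|\psi\kt|^2$ to the angle $\omega_r-\theta$. The participation ratio is $\mathrm{PR}=1/\sum_r|\br\phi_r|\psi\kt|^4$. Put $\Lambda(p)=\pi\,\mathrm{dist}(p,\mathbb Z)$, let $\varphi=\Lambda$ for $B$ and $\varphi=0$ for $B_S$, and define for $t\ge0$
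\beq
c_t=2^{-t/2}\int_0^1\exp\Big(i\sum_{j=0}^{t-1}\varphi(2^jp)\Big)dp,\qquad c_{-t}=\overline{c_t},\qquad \Gamma=\sum_{t\in\mathbb Z}|c_t|^2 .
\label{ct}
\eeq

(I) \emph{From any orthonormal eigenbases of $W$ and $R$ one can remove $o(N)$ states so that the strength functions of those remaining converge weakly to $\rho(\omega)\,d\omega$, and}
\beq
\rho(\omega)=\frac1{2\pi}\sum_tc_te^{-it\omega},\qquad \mathrm{PR}\le(1+o(1))\frac N{2\Gamma}.
\label{law}
\eeq
\emph{For $B_S$ we have $\rho=1/[2\pi(3-2\sqrt2\cos\omega)]$ and $2\Gamma=6$. For $B$ we have $2\Gamma>4.6$. With no states removed, $\mathrm{PR}\le(1+o(1))N/4$ for $B_S$ and $\mathrm{PR}\le(1+o(1))N/3$ for $B$.}

The other two statements hold for an arbitrary sequence of normalized eigenstates $\psi$ of $B$ with $N\to\infty$.

(II) \emph{For every $\delta>0$ and every continuous $f$ on the circle,}
\beq
\max_{0\le t\le(1-\delta)K}\big|\br S^t\psi|f(\hat q)|S^t\psi\kt-\br\psi|f(\hat q)|\psi\kt\big|\longrightarrow0 .
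\label{shuffle}
\eeq

Let $U=e(\hat q)$ and $V=e(\hat p)$. A semiclassical measure is a probability measure $\mu$ on the torus such that $\br\psi|U^jV^m|\psi\kt\to\int e(jq+mp)\,d\mu$ for all integers $j,m$, along some sequence of eigenstates. Equivalently, it is a weak limit of their Husimi distributions.

(III) \emph{Every semiclassical measure of $B$ is $T$-invariant, and its Kolmogorov--Sinai entropy satisfies $h(\mu)\ge\frac12\log2$. For every nonempty open set $\mathcal O$ there is $c_{\mathcal O}>0$ such that $\mu(\mathcal O)\ge c_{\mathcal O}$ for all these measures.}

We begin with some exact relations. The operator $V$ is the shift $\psi(x)\mapsto\psi(x+1)$. Let $\tilde V$ shift each half separately, with antiperiodic ends. Equation~(\ref{B}) gives
\beq
V^2B=B\tilde V .
\label{VB}
\eeq
The vector $(V^j-\tilde V^j)\psi$ involves only the values of $\psi$ within $|j|$ of the two cuts, $x=0$ and $x=M$. Likewise $U$ shifts $k$, while $U^2$ shifts $l$ within each half. So $(U^jB-BU^{2j})\psi$ involves only the values of $\widehat{B\psi}$ within $|j|$ of $k=0$ and $k=M$. Both differences have rank at most $2|j|$.

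Apply $G_N$ to $S\psi$ and compare with Eq.~(\ref{B}). In the basis $(a,l)$ defined by $G_M\oplus G_M$, the operator $B^{-1}S$ conserves $l$ and acts on $a$ by
\beq
\frac1{\sqrt2}\begin{pmatrix}e^{i\pi l/N}&e^{-i\pi l/N}\\-ie^{i\pi l/N}&ie^{-i\pi l/N}\end{pmatrix}.
\label{block}
\eeq
This is a form of the factorization in \cite{L07}. The diagonal entries are $2^{-1/2}e^{i\Lambda(p)}$ at $p=(aM+l)/N$, so $B_S=e^{i\Lambda(\hat p)}B$. For either map put $A=W^{-1}S$, and split it into its parts $A^d$ and $A^o$, diagonal and off-diagonal in $a$. Then
\beq
A^d=2^{-1/2}\,W^{-1}e^{i\varphi(\hat p)}W .
\label{Ad}
\eeq
The Hermitian part of $e^{-i\pi/4}$ times (\ref{block}) is the scalar $2^{-1/2}\cos(\pi l/N-\pi/4)\ge\frac12$. For $B_S$ the Hermitian part of $A$ is $2^{-1/2}$. Hence every eigenstate obeys
\beq
|\br\psi|S|\psi\kt|\ge b,\qquad b=\tfrac12\ \mbox{ for }B,\qquad b=2^{-1/2}\ \mbox{ for }B_S.
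\label{first}
\eeq

To prove (I) we need all the Fourier coefficients of the strength function. For $t\ge1$ they are $\br\psi|C_t|\psi\kt$, where
\[
C_t=W^{-t}S^t=A_{t-1}\cdots A_1A_0,\qquad A_j=W^{-j}AW^j.
\]
Let $\tau=N^{-1}\mathrm{Tr}$ and $\|X\|_2^2=\tau(X^\dagger X)$. For uniformly bounded operators write $X\approx Y$ if $\|X-Y\|_2\to0$, a relation preserved by sums and products. The rank bounds and Eq.~(\ref{VB}) give $W^{-1}UW\approx U^2$ and $WVW^{-1}\approx V^2$. For $B_S$ this uses that $\Lambda$ is Lipschitz. The spectra of $U$ and $V$ are equidistributed, so these relations extend from polynomials to Riemann integrable functions.

Let $Z_j=W^{-j}(P_0-P_1)W^j$, so that $Z_{-1}=\Pi_0-\Pi_1$. It follows that $Z_j\approx(-1)^{a_j}$, where $a_j$ is a digit of $\hat q$ for $j\ge0$ and of $\hat p$ for $j<0$. Now $UV\approx VU$, and $\tau(U^jV^m)\to0$ unless $j=m=0$. So under $\tau$ the $Z_j$ become commuting, independent, fair signs. By Eq.~(\ref{Ad}), $A_j^d$ becomes the random variable $2^{-1/2}\exp[i\varphi(0.a_ja_{j-1}\ldots)]$.

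The off-diagonal part flips a single digit. Indeed $A^o$ anticommutes with $Z_0$ and commutes with $\tilde V\approx V$. It also satisfies $A^oU^2\approx U^2A^o$, because its entries vary slowly with $l$. Thus $A_j^o$ anticommutes with $Z_j$ and asymptotically commutes with every other $Z_{j'}$. Consider a product of factors $A_j$ or $A_j^\dagger$ in which no index is repeated, and expand it into diagonal and off-diagonal parts. A term with an off-diagonal factor of index $j$ asymptotically changes sign under conjugation by $Z_j$, so its normalized trace tends to zero. Writing $\gamma_t=2^{-t/2}\exp[i\sum_{j=0}^{t-1}\varphi(0.a_ja_{j-1}\ldots)]$, we obtain
\beq
\tau(C_t)\to\int\gamma_t\,dq\,dp=c_t,\qquad
\tau(C_t^\dagger W^{-s}C_tW^s)\to\int\overline{\gamma_t}\;(\gamma_t\circ T^s)\,dq\,dp\quad(s\ge t).
\label{traces}
\eeq

These limits identify the four measures of closeness computed numerically in \cite{L05}. The overlap $|\tau(W^\dagger S)|$ tends to $|c_1|$, which is $2/\pi$ for $B$ and $2^{-1/2}$ for $B_S$. The relative randomness \cite{KZ} is $R_1=|\tau(A_0^\dagger A_1)|$, and it tends to $\frac12|\int_0^1e^{i\varphi(p)-i\varphi(2p)}dp|$. This equals $(26-8\sqrt2)^{1/2}/(3\pi)\simeq0.407$ for $B$, and $1/2$ for $B_S$.

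We pass to individual states by the usual variance argument of quantum ergodicity (see \cite{DNW}), although $C_t$ has no classical symbol. With $Y=C_t-c_t$, a sum over an eigenbasis satisfies
\[
\frac1N\sum_\psi|\br\psi|Y|\psi\kt|^2\le\Big\|\frac1n\sum_{j=0}^{n-1}W^{-jt}YW^{jt}\Big\|_2^2 .
\]
The diagonal terms on the right contribute at most $4/n$. By Eq.~(\ref{traces}) the others tend to covariances of $\gamma_t$, which decay since $T$ is mixing. Let $N\to\infty$ and then $n\to\infty$. The left side tends to zero for each $t$. Chebyshev's inequality and a diagonal argument now give the convergence to $\rho$.

For fixed $t\ge1$ the traces of $S^t$ and $RS^t$ are at most $2^t+2$, as they count solutions of $2^tn\equiv\pm n$ modulo $N-1$. Let $f=\sum_t f_te^{it\omega}$ be a trigonometric polynomial. The Cauchy--Schwarz inequality within the parity sector of $\psi$ therefore gives
\[
\Big|\sum_r|\br\phi_r|\psi\kt|^2f(\omega_r-\theta)\Big|^2\le\frac1{\mathrm{PR}}\Big(\frac N2\sum_t|f_t|^2+O(1)\Big).
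\]
Taking $f_t=\overline{c_t}$ for $|t|\le n$, and then $n\to\infty$, proves the bound in Eq.~(\ref{law}). For an arbitrary eigenstate take $f=1+2b\cos(\omega-\omega')$, where $\omega'$ is the phase of $\br\psi|C_1|\psi\kt$. Equation~(\ref{first}) then gives $\mathrm{PR}\le(1+o(1))N/(2+4b^2)$, as claimed.

For $B_S$ we have $c_t=2^{-|t|/2}$. So $\Gamma=3$, and $\rho$ is the stated Poisson kernel, the circular form of a Breit--Wigner line. For $B$, the function $\Lambda-\pi/4$ has only odd harmonics. The variables $\Lambda(2^jp)$ are therefore uncorrelated, each with variance $\pi^2/48$. From $\cos z\ge1-z^2/2$ we get $|c_t|\ge2^{-t/2}(1-\pi^2t/96)$, and the terms $|t|\le6$ already give $\Gamma>2.3$. This proves (I).

We now turn to statements about every eigenstate of $B$. Errors of small rank can no longer be discarded, as a single state might live on them. We rule this out in three steps: there is little weight near the middle cut, there is no bound state at the corner, and there is no diffracted wave at intermediate scales. From here on $\psi$ denotes any sequence of normalized eigenstates of $B$.

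Let $d(x)$ be the distance from $x$ to $N\mathbb Z$, and define the multiplication operators $L=\log_2d(x)$ and $\tilde L=\log_2d(2x)$. Classically $T$ takes $\tilde L$ to $L$, so diffraction is measured by
\[
D=LB-B\tilde L,\qquad D_g=g(L)B-Bg(\tilde L).
\]
Summing a geometric series in Eq.~(\ref{B}) gives
\beq
B(y,aM+x)=\frac{\zeta_a(y)}{N\sin[\pi(y-2x)/N]},\qquad 0<x<M,
\label{kernel}
\eeq
where $\zeta_a(y)=i\,e(ay/2)[1+e(y/2)]/\sqrt2$ has modulus one. Thus $|B(y,x)|\le1/(2|s-s'|)$, with $s=d(y)$ and $s'=d(2x)$. For $\gamma>0$ put
\[
w_\gamma(z)=z^{-1/2}\min(z,1/z)^\gamma,\qquad \kappa_\gamma(s,s')=s^{-1}w_\gamma(s'/s).
\]
Schur's test with the weight $s^{-1/2}$ shows that $\kappa_\gamma$ is bounded on $\ell^2\{\frac12,1,\frac32,\ldots\}$. Since $|s-s'|=2\sqrt{ss'}\sinh(\frac12|\log(s/s')|)$, we have
\beq
|B(y,x)|\,|L(y)-\tilde L(x)|^j\le C\kappa_{1/4}(s,s'),\qquad j=1,2.
\label{schur}
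\eeq
Each value of $s$ or $s'$ occurs at most four times. With Taylor's formula we conclude that
\beq
\|D\|\le C,\qquad \|D_g-g'(L)D\|\le C\sup|g''|,
\label{Dg}
\eeq
uniformly in $N$. For an eigenstate we also have the virial identity
\beq
\br B\psi|D_g\psi\kt=\br\psi|g(L)-g(\tilde L)|\psi\kt .
\label{virial}
\eeq

The first step is the case $g(L)=L$. The function $L-\tilde L+1$ is nonnegative, and it is at least $\log_2[1/(4\eps)]$ when $|x-M|\le\eps N$ and $\eps\le1/8$. Its expectation is bounded, so with time reversal
\beq
\sum_{|x-M|\le\eps N}|\psi(x)|^2+\sum_{|k-M|\le\eps N}|\hat\psi(k)|^2\le\frac C{\log(1/\eps)},\qquad 0<\eps\le\tfrac18 .
\label{flux}
\eeq
Here $\eps$ may depend on $N$. In particular $\psi(M+x)$ and $\hat\psi(M+x)$ tend to zero for fixed $x$.

The second step is to show the same at the corner:
\beq
\psi(x)\to0\quad\mbox{and}\quad\hat\psi(x)\to0\qquad\mbox{for each fixed }x\in\mathbb Z+\tfrac12 .
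\label{nobound}
\eeq
By time reversal it is enough to treat $\psi$. Pass to a subsequence on which $\psi(x)\to\xi(x)$ for each $x$, and $\sqrt2e^{-i\theta}\to\lambda$. Then $\xi\in\ell^2$. The functions $F_\pm(z)=\sum_{\pm x>0}\xi(x)e(-xz)$ are analytic in opposite half-planes. They have locally $L^2$ boundary values and obey $|F_\pm(z)|\le C|\mathrm{Im}\,z|^{-1/2}$. Recall that such a function vanishes identically if its boundary values vanish on an interval.

Test Eq.~(\ref{B}) against a smooth function of $p$ supported inside one half. The resulting coefficients of $\psi(x)$ decay rapidly away from the cuts, uniformly in $N$, and the cut at $M$ drops out by Eq.~(\ref{flux}). In the limit, almost everywhere,
\beq
F_+(p)+F_-(p)=\begin{cases}\lambda F_+(2p),&0<p<\frac12,\\ -\lambda F_-(2p),&\frac12<p<1.\end{cases}
\label{RH}
\eeq
Put $F_\pm^j(z)=\lambda^{-j}F_\pm(2^{-j}z)$ and $\Phi_j=F_-^0+\cdots+F_-^j$. On the interval $(1,2)$ we have $\Phi_j=-F_+^j$ for all $j\ge1$. The second line of Eq.~(\ref{RH}) gives the case $j=1$, and the first line gives the induction. Since $|\lambda|^2=2$,
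\beq
\sum_{j\ge1}\|\Phi_j\|^2_{L^2(1,2)}=\|F_+\|^2_{L^2(0,1)}<\infty .
\label{summable}
\eeq
We can thus choose $j_n\in[2^n,2^{n+1})$ with $\|\Phi_{j_n}\|_{L^2(1,2)}\le C2^{-n/2}$.

By Morera's theorem the first line of Eq.~(\ref{RH}) continues $F_-$ analytically across $(0,\frac12)$, still with the bound $C|\mathrm{Im}\,z|^{-1/2}$. For $j\ge2$ the functions $F_-^j$ are then analytic in $|z-1|<\frac12$ and obey this same bound. By the mean value property they are uniformly bounded in $|z-1|\le\frac14$. Hence $\int_1^z(\Phi_{j_{n+1}}-\Phi_{j_n})$ is analytic and at most $C2^n$ on this disc, and it is at most $C2^{-n/2}$ on the radius $[1,\frac54]$.

In the disc slit along that radius, the harmonic measure of the slit exceeds $3/4$ near $z=1$. The two-constants theorem bounds the integral there by $C2^{-3n/8+n/4}$, which is summable. So $\Phi_{j_n}-\Phi_{j_1}$ converges to an analytic function in a full neighbourhood of $1$. The limit $\Phi$ of $\Phi_{j_n}$ is therefore analytic in a half-disc about $1$, with $L^2$ boundary values. These vanish to the right of $1$ by Eq.~(\ref{summable}), so $\Phi=0$.

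To the left of $1$, however, the identity $\Phi_j(p)=\lambda\Phi_{j+1}(2p)-\lambda F_-(2p)$ and Eq.~(\ref{summable}) give $\Phi(p)=-\lambda F_-(2p)$. Thus $F_-=0$, and then $F_+=0$ by Eq.~(\ref{RH}). This proves Eq.~(\ref{nobound}).

For the third step, call a vector depending on $N$ and $\eps$ \emph{negligible} if $\lim_{\eps\to0}\limsup_{N\to\infty}$ of its norm is zero. We show that
\beq
\one_{d\le\eps N}\,D\psi\quad\mbox{and}\quad\one_{d\le\eps N}\,(P_0-\Pi_0)\psi\quad\mbox{are negligible.}
\label{nodiff}
\eeq
The idea is that a slowly varying wave on one side of a cut has frequencies of both signs. The map sends one sign to $p=1/2$, which Eq.~(\ref{flux}) forbids. Precisely, we claim that for continuous $f$ on $(0,\infty)$ with $|f|\le Cw_{1/4}$, the vector
\beq
v_f(s)=\frac1s\sum_{0<x<N/4}f(x/s)\,\psi(x),\qquad s\in\mathbb Z+\tfrac12,\quad 0<s\le\eps N,
\label{average}
\eeq
is negligible.

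We have $\|v_f\|\le C\sup|f/w_{1/8}|$. In this norm the functions $\check g(z)=\int g(\nu)e(\nu z)\,d\nu$, with $g\in C_c^\infty(0,\infty)$, are dense among continuous $f$ for which $f/w_{1/8}$ vanishes at $0$ and $\infty$. Indeed, a functional annihilating them is a tempered measure on $(0,\infty)$ whose Fourier transform vanishes on a half-line. That transform is the boundary value of a function analytic in a half-plane, so the measure is zero. We may therefore assume $f=\check g$.

The components with $s\le1/\eps$ tend to zero, because Eq.~(\ref{nobound}) means weak convergence to zero in $\ell^2$. For the others, let $u$ be the $M$-antiperiodic extension of $\psi|_{(0,M)}$. Replace $\psi$ by $u$ in Eq.~(\ref{average}) and sum over all half-integers $x$. The added terms with $-\sqrt\eps N<x<0$ are negligible, by Schur's test and Eq.~(\ref{flux}). The remaining added terms have $|x|\ge\sqrt\eps N$. As $|\check g(z)|\le C/z^2$, they contribute $O(s(\sqrt\eps N)^{-3/2})$ to each component, and $O(\eps^{3/4})$ in norm. For small $\eps$, Poisson summation evaluates the full sum as
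\[
\frac1{\sqrt M}\sum_{l>0}g(sl/M)\,(G_Mu)(-l).
\]
Here $|(G_Mu)(-l)|=|\hat\psi(M-l)|$ by Eq.~(\ref{B}), and only $l\le C_g\eps M$ occur. The kernel $M^{-1/2}g(sl/M)$ has norm at most $C_g$, by Schur's test with weights $s^{-1/2}$ and $l^{-1/2}$. The momentum part of Eq.~(\ref{flux}) proves the claim.

Now take the rows $y=\pm s$ of $D$ and the rows $y=-s$ of $BP_0$, with $s\le\eps N$. The columns with $|x-M|\le\sqrt\eps N$ give a negligible vector, by Eq.~(\ref{flux}). For the other columns with $d(x)\ge N/4$ we have $s/d(2x)\le\sqrt\eps$, so both kernels are at most $C\eps^{1/16}\kappa_{1/8}$. For $0<x<N/4$, replacing the sine in Eq.~(\ref{kernel}) by its argument changes $B(y,x)$ by $O(1/N)$. This changes both operators by $O(\sqrt\eps\log(1/\eps))$ in Hilbert--Schmidt norm. Up to a phase in each row, what remains is of the form (\ref{average}), with
\[
f(z)=\frac{\log_2(2z)}{\pi(2z\mp1)}\quad\mbox{for }D,\qquad f(z)=\frac1{\pi(2z+1)}\quad\mbox{for }BP_0 .
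\]
The columns $-N/4<x<0$ follow by parity, which proves the first half of Eq.~(\ref{nodiff}). For the second half, on $-\eps N\le y<0$ we have $(P_0-\Pi_0)\psi=-e^{-i\theta}BP_0\psi$, just shown to be negligible. The other side of the cut again follows by parity.

We can now prove (II). Fix an integer $m\ge1$ and put $h_t=2^tm$ and $\sigma_t=\br\psi|V^{h_t}|\psi\kt$. We shall show that
\beq
\max_{0\le t\le(1-\delta)K}|\sigma_t-\sigma_0|\to0 .
\label{sigma}
\eeq
Fix $0<\eta\le\delta/10$ and let $\ell=\eta K$. Define
\[
\varrho=\|\one_{L\le(1-\delta/2)K}D\psi\|,\qquad \Delta=\|\one_{|x-M|\le N^{1-\delta/2}}\,\psi\|^2 .
\]
By Eqs.~(\ref{nodiff}) and (\ref{flux}), $\varrho\to0$ and $\Delta\le C/(\delta K)$. The estimates below hold for large $N$, uniformly in $0\le t\le(1-\delta)K$.

First, a narrow band of scales carries little weight. Choose $g$ with $0\le g'\le1$ and $|g''|\le C/\ell$, such that $g'=1$ on $[t-1,t+3\ell+1]$ and $g'=0$ outside $[t-\ell,t+4\ell]$. Where $d\le N/4$ we have $\tilde L=L+1$, so $g(\tilde L)-g(L)\ge\one_{t-1\le L\le t+3\ell}$. Where $d>N/4$, this difference is at least $-5\ell$, and it vanishes unless $|x-M|\le N^{1-\delta/2}$. Equations (\ref{Dg}) and (\ref{virial}) give
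\beq
\|\one_{t-1\le L\le t+3\ell}\,\psi\|^2\le5\ell\Delta+\varrho+C/\ell\le C\eta/\delta+o(1).
\label{band}
\eeq

Take a smooth function $0\le\chi\le1$, equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,\infty)$. Set
\[
\chi_t=\chi\Big(\frac{L-t}\ell\Big),\qquad\tilde\chi_t=\chi\Big(\frac{\tilde L-1-t}\ell\Big),\qquad \sigma_t'=\br\chi_t\psi|V^{h_t}|\chi_t\psi\kt .
\]
Thus $\chi_t$ removes a neighbourhood of the cut at $0$, and $\tilde\chi_t$ removes the same neighbourhood of both cuts. A pair of sites $(x,x+h_t)$ contributing to $\sigma_t-\sigma_t'$ has both members in $L\le t+3\ell$, and at least one in $L\ge t-1$. By Eq.~(\ref{band}),
\beq
|\sigma_t-\sigma_t'|\le C\sqrt{\eta/\delta}+o(1).
\label{cut}
\eeq

Next write $\chi_{t+1}B\psi=B\tilde\chi_t\psi+r_t$. By Eq.~(\ref{Dg}),
\[
\|r_t\|\le C\ell^{-1}\|\one_{\ell\le L-t-1\le2\ell}\,D\psi\|+C\ell^{-2}.
\]
Each site belongs to at most $\ell+1$ of these windows, so the Cauchy--Schwarz inequality gives $\sum_t\|r_t\|\le C\varrho\sqrt{K/\ell}+CK/\ell^2\to0$. The eigenvalue equation and Eq.~(\ref{VB}) give
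\[
\sigma_{t+1}'=\br\tilde\chi_t\psi|\tilde V^{h_t}|\tilde\chi_t\psi\kt+O(\|r_t\|).
\]
We may replace $\tilde V$ by $V$ here, since $\tilde\chi_t$ vanishes within $h_t$ of both cuts.

The result differs from $\sigma_t'$ only through pairs of sites that are both within $2^{t+3\ell}$ of $M$. One member of each such pair lies in $J_t=\{2^{t-1}\le|x-M|\le2^{t+3\ell}\}$. The difference is therefore at most $2\sqrt\Delta\,\|\one_{J_t}\psi\|$. Each site lies in at most $3\ell+2$ of the sets $J_t$, so
\[
\sum_t|\sigma_{t+1}'-\sigma_t'|\le C\Delta\sqrt{K\ell}+o(1)\le C\sqrt\eta/\delta+o(1).
\]
Combine this with Eq.~(\ref{cut}), let $N\to\infty$, and then let $\eta\to0$. This proves Eq.~(\ref{sigma}).

Approximating $f$ by trigonometric polynomials and using time reversal, we have
\beq
\br\psi|f(2^t\hat p)-f(\hat p)|\psi\kt\to0,\qquad\br\psi|f(2^t\hat q)-f(\hat q)|\psi\kt\to0,
\label{digits}
\eeq
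uniformly in $t\le(1-\delta)K$. Since $S^t$ moves $q$ to $2^tq+O(N^{-\delta})$ modulo one, (II) follows. In other words, almost all blocks of binary digits of the position, and of the momentum, have the same statistics as the leading block.

We turn to (III), beginning with invariance, which is not automatic for a discontinuous map. Along a subsequence, let $\mu_a$ and $\mu_a'$ be the limiting measures of $P_a\psi$ and $\Pi_a\psi$. They are supported in the closed vertical and horizontal halves respectively. By Eqs.~(\ref{flux}) and (\ref{nobound}), any term involving a bounded number of values of $\psi$ or $\hat\psi$ next to the cuts tends to zero. This applies to $[V^j,P_a]\psi$ and $[U^j,\Pi_a]\psi$, so $\mu=\mu_0+\mu_1=\mu_0'+\mu_1'$. It also applies to the finite-rank terms described after Eq.~(\ref{VB}). Since $\Pi_a\psi=e^{-i\theta}BP_a\psi$, we find
\beq
\int f(q,2p)\,d\mu_a'=\int f(2q,p)\,d\mu_a
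\label{inv}
\eeq
for all continuous $f$ on the torus.

By Eq.~(\ref{flux}) the lines $q=1/2$ and $p=1/2$ have no mass. By Eq.~(\ref{nodiff}), $\mu_a$ and $\mu_a'$ have the same restriction to the line $q=0$. Equation~(\ref{inv}) makes this restriction invariant under $p\mapsto2p$, and it is supported in $[a/2,(a+1)/2]$. Every orbit that stays in such a half-circle ends at $0$, so the restriction is concentrated at the corner. Time reversal gives the same for the line $p=0$. Thus $\mu$ is a possible atom at the fixed point plus a measure carried off these four lines. For the latter, Eq.~(\ref{inv}) is exactly $T$-invariance. In particular the marginals $\mu_q$ and $\mu_p$ are invariant under doubling, give no mass to nonzero dyadic rationals, and both have entropy $h(\mu)$.

For the entropy we use the uncertainty principle, as Anantharaman and Nonnenmacher did for the Walsh map \cite{AN}. Let $H(\psi)$ be the Shannon entropy of $|\psi(x)|^2$, and let $H_r$ be that of the first $r$ digits under $\mu_q$. The first $n=\lfloor(1-\delta)K/r\rfloor$ blocks of $r$ digits determine $x$ up to $2^{r+1}N^\delta$ choices. Merging the two constant blocks lowers the entropy of a block by at most $\log2$, and gives a partition of the circle with $\mu_q$-null boundary. By Eq.~(\ref{digits}) and subadditivity,
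\[
H(\psi)\le n\,[H_r+\log2+o(1)]+\delta\log N+O(r).
\]
Let $N\to\infty$, then $r\to\infty$ and $\delta\to0$. The same argument applies to $\hat\psi$, and so
\beq
\limsup H(\psi)/K\le h(\mu),\qquad\limsup H(\hat\psi)/K\le h(\mu).
\label{entropy}
\eeq
All entries of $G_N$ have modulus $N^{-1/2}$, so $H(\psi)+H(\hat\psi)\ge\log N=K\log2$ \cite{MU}. Hence $h(\mu)\ge\frac12\log2$.

For the support we follow the counting strategy of Dyatlov and Jin \cite{DJ}, and use the fractal uncertainty principle of Bourgain and Dyatlov \cite{BD} in the form given in \cite{Dy}. Let $\hbar=1/(2\pi N)$ and $\mathcal Ff(p)=\sqrt N\int e(-Nqp)f(q)\,dq$. A closed set is $\nu$-porous if every interval $I$ with $\hbar\le|I|\le1$ contains an interval of length $\nu|I|$ that misses it. The principle states that for each $\nu>0$ there are $C,\beta>0$ such that $\|\one_{\mathcal Y}\mathcal F\one_{\mathcal X}\|\le CN^{-\beta}$ on $L^2(\mathbb R)$, for all $\nu$-porous $\mathcal X,\mathcal Y\subset[0,1]$.

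To put this on the lattice, let $X,Y$ be sets of sites. Let $\mathcal X,\mathcal Y$ be the closed $c/N$-neighbourhoods of $X/N$ and $Y/N$, with $c=1/100$, and suppose they are $\nu$-porous. For $u$ supported on $X$, the function equal to $\sqrt N u(x)$ on the interval around $x/N$ has norm $\sqrt{2c}\,\|u\|$. Its transform is $Q(p)\sin(2\pi cp)/(\pi p)$, where $Q(p)=\sum_xu(x)e(-xp)$, and the last factor is bounded below on $[0,1]$. Hence $\|Q\|_{L^2(\mathcal Y)}\le CN^{-\beta}\|u\|$. The same holds for $Q'/N$, which has the same form. On each interval of $\mathcal Y$, the Sobolev inequality bounds $|Q(k/N)|^2/N$ by $C\int(|Q|^2+|Q'/N|^2)$. Therefore
\beq
\|\one_YG_N\one_X\|\le CN^{-\beta}.
\label{fup}
\eeq

Suppose that $\mu(\mathcal O)=0$. The set $\mathcal O$ contains the dyadic rectangle of some nonconstant binary word $w$, of length $r$ say. By invariance, $\mu_q$ gives no mass to the closed dyadic interval of $w$, and $\mu_p$ gives none to that of the reversed word. Divide the digits of $q$ into $n=\lfloor K/r\rfloor$ blocks. By Eq.~(\ref{digits}), in which $\delta$ is arbitrary, the expected fraction of blocks equal to $w$ tends to zero. Fix $\alpha>0$. By Markov's inequality, $\psi$ lives up to $o(1)$ on the set $X$ where this fraction is at most $\alpha$. Likewise $\hat\psi$ lives on the corresponding set $Y$, so $\|\one_YG_N\one_X\|\to1$.

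Partition $X$ and $Y$ according to exactly which blocks equal the word in question. In each piece at least one value of every block is forbidden. Every cell of length $2^{-r(j-1)}$, with $j\le n$, thus contains an empty cell of length $2^{-rj}\ge1/N$. At smaller scales there are the gaps between lattice points. The neighbourhoods of all the pieces are therefore $\nu$-porous, with $\nu$, and hence $\beta$, depending only on $r$. For small $\alpha$ each set has at most $\sum_{j\le\alpha n}\binom nj\le N^{\beta/4}$ pieces. Equation~(\ref{fup}) then gives $\|\one_YG_N\one_X\|\le CN^{-\beta/2}$, a contradiction.

So $\mu(\mathcal O)>0$. The semiclassical measures form a weakly compact set, by a diagonal argument, and $\mu(\mathcal O)$ is lower semicontinuous on it. Its minimum $c_{\mathcal O}$ is therefore positive, which completes the proof of (III).

We remark on two consequences. Since entropy is affine and at most $\log2$, periodic orbits, the corner included, can carry at most half the weight of a semiclassical measure. Also $H(\psi)$ is at least the logarithm of the participation ratio in the position basis. By Eq.~(\ref{entropy}), eigenstates for which that ratio is $N^{1-o(1)}$ must equidistribute in phase space. Any exception to equidistribution must therefore be compressed in position by a power of $N$ along a subsequence, as is reported numerically for the multifractal states of \cite{ML}.

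In conclusion, the shuffle determines the line shape of almost every eigenstate of the quantum baker's map, and constrains the classical limit of all of them. In the compression factor $2\Gamma$, the $2$ comes from parity and $\Gamma$ from the line shape. Our bound is on the participation ratio in the $S$-basis itself. A bound on its ratio to the position-basis value, the comparison made in \cite{L05}, would need information on individual components. Statements (II) and (III) have been proved for $B$ only, and without a rate. They exclude localization on any proper closed set, but do not decide whether the area is the only semiclassical measure.

\begin{thebibliography}{99}
\bibitem{BV} N. L. Balazs and A. Voros, Ann. Phys. (N.Y.) {\bf 190}, 1 (1989).
\bibitem{Sar} M. Saraceno, Ann. Phys. (N.Y.) {\bf 199}, 37 (1990).
\bibitem{Shor} P. W. Shor, SIAM J. Comput. {\bf 26}, 1484 (1997).
\bibitem{L05} A. Lakshminarayan, \emph{Shuffling cards, factoring numbers, and the quantum baker's map}, arXiv:nlin/0505057.
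\bibitem{LM} A. Lakshminarayan and N. Meenakshisundaram, \emph{Using the Hadamard and related transforms for simplifying the spectrum of the quantum baker's map}, arXiv:nlin/0603002.
\bibitem{ES} L. Ermann and M. Saraceno, \emph{Generalized quantum baker maps as perturbations of a simple kernel}, arXiv:nlin/0606021.
\bibitem{L07} A. Lakshminarayan, \emph{The modular multiplication operator and the quantized bakers maps}, arXiv:0707.2155.
\bibitem{PVSG} A. M. Patoary, A. Vikram, L. Shou and V. Galitski, \emph{Chaotic roots of the modular multiplication dynamical system in Shor's algorithm}, arXiv:2306.16446.
\bibitem{DNW} M. Degli Esposti, S. Nonnenmacher and B. Winn, Commun. Math. Phys. {\bf 263}, 325 (2006).
\bibitem{Shou} L. Shou, \emph{Eigenstates and spectral projection for quantized baker's map}, arXiv:2306.04908.
\bibitem{AN} N. Anantharaman and S. Nonnenmacher, \emph{Entropy of semiclassical measures of the Walsh-quantized baker's map}, arXiv:math-ph/0512052.
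\bibitem{Gut} B. Gutkin, \emph{Entropic bounds on semiclassical measures for quantized one-dimensional maps}, arXiv:0802.3400.
\bibitem{DJ} S. Dyatlov and L. Jin, Acta Math. {\bf 220}, 297 (2018).
\bibitem{Sch} N. Schwartz, \emph{The full delocalization of eigenstates for the quantized cat map}, arXiv:2103.06633.
\bibitem{KZ} M. Ku\'s and K. \.Zyczkowski, Phys. Rev. A {\bf 44}, 956 (1991).
\bibitem{MU} H. Maassen and J. B. M. Uffink, Phys. Rev. Lett. {\bf 60}, 1103 (1988).
\bibitem{BD} J. Bourgain and S. Dyatlov, Ann. of Math. {\bf 187}, 825 (2018).
\bibitem{Dy} S. Dyatlov, \emph{An introduction to fractal uncertainty principle}, arXiv:1903.02599, Sec.~2.3.
\bibitem{ML} N. Meenakshisundaram and A. Lakshminarayan, \emph{Multifractal eigenstates of quantum chaos and the Thue-Morse sequence}, arXiv:nlin/0412042.
\end{thebibliography}

\end{document}
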